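\documentclass[12pt]{article}
\usepackage{amssymb,amsmath,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{example}[theorem]{Example}
\newcommand\al{\alpha}
\newcommand\be{\beta}
\newcommand\de{\delta}
\newcommand\ep{\varepsilon}
\newcommand\ze{\zeta}
\newcommand\Ga{\Gamma}
\newcommand\RR{\mathbb R}
\newcommand\F{\mathcal F}
\newcommand\A{\mathcal A}
\newcommand\D{\mathcal D}
\newcommand\Diff{\operatorname{Diff}}
\newcommand\pv{\operatorname{p.v.}}
\title{Analytic approximation of foliations\\ via holonomy expansion}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We show that a smooth cooriented codimension one foliation of a closed oriented 3--manifold is a $C^\infty$ limit of real analytic foliations if its holonomy is expanding and preserves no non-zero distributional quadratic differential. This covers every minimal expanding foliation whose holonomy is not locally discrete, and the corresponding actions of surface groups on the circle.
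\end{abstract}

\section{Introduction}

A smooth foliation need not have any real analytic foliation near it. Every closed oriented 3--manifold carries a smooth foliation of codimension one \cite{Li}, whereas the closed transversals of an analytic one have infinite order in the fundamental group \cite{Ha}. For foliations without Reeb components this obstruction vanishes \cite{No}, and one is left with the approximation problem: which of them are $C^\infty$ limits of analytic foliations? A defining 1--form is easily approximated by analytic forms. The difficulty is to restore integrability when no cut-off functions are available.

The classical positive results depend on a special transverse structure. A foliation defined by a closed form is a limit of fibrations \cite{Ti}. A flat circle bundle of maximal Euler number over a hyperbolic surface is transversely projective, hence analytic \cite{Gh}. Further analytic examples are assembled from projective pieces \cite{Th}; see \cite{KMM} for recent work in this direction. For flat circle bundles, Herman's conjugacy theorem \cite{He} allows one to correct a small error inside a subsurface whose holonomy is made of suitable rotations.

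We solve the approximation problem under dynamical hypotheses, with no assumption on the topology of the manifold. A foliation is called {\it expanding} if, starting from any point, holonomy maps can have arbitrarily large derivative. For circle actions this is the absence of non-expandable points, studied in \cite{DKN}. Theorem \ref{main} states that an expanding foliation with no non-zero holonomy invariant distributional quadratic differential is a $C^\infty$ limit of analytic foliations. By Theorem \ref{minimal}, the same holds for every minimal expanding foliation whose holonomy is not locally discrete. We know of no earlier $C^\infty$ approximation theorem for these classes. The solution is partial: we do not decide the problem for non-expanding foliations, nor for expanding ones which have an invariant differential.

The proof is a Newton iteration in shrinking complex strips, as in \cite{Mo}, where only the time of a transverse flow is complexified. The linearized equation is the top differential in the deformation complex of the foliation \cite{Hei}. Conjugation by the weight that measures analyticity turns it into a leafwise Witten differential \cite{Wi} whose large parameter is an operator, and expansion gives the required sign. Frequency weights are used to exploit expansion in the theory of Ruelle resonances \cite{FS}, including the analytic case \cite{GJ}.

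The paper is organized as follows. Sect.~\ref{s2} recalls the curvature equation and its linearization. Sect.~\ref{s3} produces a defining form adapted to the expansion. The linearized equation is solved in Sect.~\ref{s4}, and the approximation theorems are proved in Sect.~\ref{s5}. Examples are given in Sect.~\ref{s6}, and the Appendix contains two auxiliary results.

\section{Foliations as flat connections}\label{s2}

Throughout, $M$ is a closed connected oriented real analytic 3--manifold with a smooth volume form $\mu$, and $\F$ is a smooth foliation defined by a 1--form $\al$. Convergence of foliations means convergence of their tangent plane fields. We fix smooth vector fields $e_1,\dots,e_n$ tangent to $\F$ which span $T\F$ at every point.

\paragraph{Curvature.}
Let $Z$ be a smooth vector field with $\al(Z)=1$. We write $S$ for the Lie derivative along $Z$, and $\Phi_t=e^{tS}$ for the pull-back by its flow. Let $E\subset T^*M$ be the annihilator of $Z$, with norm $|e|^2=\sum e(e_i)^2$. A {\it connection} is a 1--form $a$ with $a(Z)=1$. Its curvature
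\[
K(a)=i_Z(a\wedge da)=da-a\wedge Sa
\]
is a section of $\Lambda^2E$, which vanishes if and only if $\ker a$ is integrable. For a section $\be$ of $E$,
\begin{equation}\label{quad}
K(a+\be)=K(a)+D_a\be-\be\wedge S\be,
\end{equation}
where $D_a\be=d\be+B(a,\be)$ and $B(a,\be)=Sa\wedge\be-a\wedge S\be$.

We pair sections $w$ of $\Lambda^2E$ with functions $u$, and sections of $E$ with each other, by
\[
\langle w,u\rangle=\int_M u\,\al\wedge w,\qquad
\langle b,e\rangle=\int_M\al\wedge b\wedge e .
\]
These pairings do not change when $\al$ is replaced by another connection, so they are $\Phi_t$--invariant and the transpose of $S$ is $-S$. Since $\al\wedge D_a\be=a\wedge d\be+\be\wedge da$, Stokes' theorem gives
\begin{equation}\label{transpose}
\langle D_a\be,u\rangle=\langle\be,A_au\rangle,\qquad
A_au=du-(Zu)a-2u\,Sa .
\end{equation}

\paragraph{Holonomy.}
Put $\eta=S\al$. In a foliation chart with transverse coordinate $t$ we have $\al=e^h dt$ and $\eta|_{T\F}=-dh|_{T\F}$. The function $h$ extends to the universal cover of each leaf, and the derivative of the holonomy from $x$ to $y$, measured with $\al$, is $e^{h(y)-h(x)}$. Thus $\F$ is {\it expanding} if $h$ is unbounded above on the universal cover of every leaf. This condition does not depend on $\al$.

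On $T\F$ we have $A_\al u=e^{-2h}d(e^{2h}u)$. Hence a distribution $u$ satisfies $A_\al u=0$ if and only if $u\al^2$ is locally of the form $U(t)\,dt^2$ for a distribution $U$. We then call $u\al^2$ an {\it invariant quadratic differential}.

\section{Subharmonic defining forms}\label{s3}

Let $\Delta=\sum e_i^2$. Transverse densities with a sign condition on their leafwise Laplacian are used in \cite{Zu} to construct contact structures. We need the following condition on a high power of the density.

\begin{proposition}\label{sub}
If $\F$ is expanding, then $\al$ can be chosen so that, for some $\nu>0$,
\begin{equation}\label{positive}
-\sum_i e_i\big(\eta(e_i)\big)+\nu\sum_i\eta(e_i)^2>0\quad\text{on }M .
\end{equation}
\end{proposition}

\begin{proof}
The local function $h$ is determined up to a function of $t$, so the operator $\mathcal L_\nu F=e^{-\nu h}\Delta(e^{\nu h}F)$ is globally defined. It suffices to find a smooth $F>0$ with $\mathcal L_\nu F>0$. Indeed, for the form $F^{1/\nu}\al$ we then have $\Delta e^{\nu h}>0$, which is \eqref{positive}.

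Let $x\in M$. In the universal cover of its leaf choose a point $y$ with $h(y)>h(x)+2$, and a closed disc $\Omega$ containing $x$ and $y$ in its interior. The map $\Omega\to M$ extends to a local diffeomorphism $\pi:\Omega\times I\to M$, with $I$ an interval around $0$, such that $\pi^*\al=e^hdt$ and $h(x,0)=0$. Take $c>2+\max|h(\cdot,0)|$. Identify $\Omega$ with the unit disc so that $y=0$ and $|x|^2=1/c$, and put $\psi(z)=1-c|z|^2$. After shrinking $I$, we have $\psi-h<-1$ for $z$ near $y$ or near $\partial\Omega$, while $\psi-h=0$ at $(x,0)$. Let
\[
F_x=\chi_1(z)\chi_2(t)\,e^{\nu(\psi-h)} .
\]
Here $\chi_1,\chi_2\ge0$ have compact support in the interiors of $\Omega$ and $I$, with $\chi_2=1$ near $0$ and $\chi_1=1$ near the set $\{\psi-h\ge-1\}$.

On that set $d\psi\ne0$, and
\[
\mathcal L_\nu F_x=\chi_2\Big(\nu^2\sum(e_i\psi)^2+\nu\Delta\psi\Big)e^{\nu(\psi-h)} .
\]
Consequently, for large $\nu$, we have $\mathcal L_\nu F_x\ge-C\nu^2e^{-\nu}$ everywhere. Moreover $F_x>0$ and $\mathcal L_\nu F_x\ge e^{-\nu/2}$ on a neighbourhood $O_x$ of $(x,0)$ independent of $\nu$. Cover $M$ by finitely many sets $\pi(O_x)$, and let $F$ be the sum of the push-forwards of the corresponding $F_x$. Then $F>0$ and $\mathcal L_\nu F\ge e^{-\nu/2}-C\nu^2e^{-\nu}>0$ for large $\nu$.
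\end{proof}

\section{Linearized equation}\label{s4}

In this section we assume that \eqref{positive} holds and that $\F$ has no non-zero invariant quadratic differential. We write $\|\cdot\|$ and $(\cdot,\cdot)$ for the $L^2$ norm and inner product.

The constants are chosen in the following order. An integer $s>2$, depending only on $\al$, $Z$, $\mu$ and the $e_i$, is fixed in Lemma \ref{high}. Next $N\ge5$ is arbitrary, and $J=4N+s+8$. Only finitely many Sobolev spaces $H^m$ then occur, and $\Phi_t$ has norm at most $Ce^{c|t|}$ on all of them. We fix $L$ larger than all the exponential rates that occur, so that $R=(L-S)^{-1}$ and $\bar R=(L+S)^{-1}$ are given by $\int_0^\infty e^{-Lt}\Phi_{\pm t}\,dt$. Finally $\rho$ and $\theta$ are small positive numbers, and the constants $C$ do not depend on them.

\paragraph{Analyticity along the flow.}
A form $f$ is {\it $\rho$--analytic} if $t\mapsto\Phi_tf\in H^N$ extends continuously to $|\operatorname{Im}t|\le\rho$, holomorphically in the interior. We put
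\[
|f|_\rho=\sup_{|y|\le\rho}\|\Phi_{iy}f\|_{H^N}.
\]
Then $|f\wedge g|_\rho\le C|f|_\rho|g|_\rho$, and $|Sf|_{\rho-\de}\le C\de^{-1}|f|_\rho$ by Cauchy's formula. For such $f$ the forms $\cos(\rho S)f$ and $\sin(\rho S)f$ are defined through $\Phi_{\pm i\rho}f$. The operators $\sec(\rho S)$ and $T=\tan(\rho S)$ are described in the Appendix.

A connection $a$ is {\it $(\rho,\theta)$--close} to $\al$ if, for $0\le j\le J$, the form $S^ja$ is $\rho$--analytic and
\[
\|\Phi_{iy}S^ja-S^j\al\|_{H^N}\le\theta\qquad\text{for }|y|\le\rho .
\]
For such a connection we put
\[
a_0=\cos(\rho S)a,\qquad
\ze=\frac1\rho\sin(\rho S)a=\frac1{2\rho}\int_{-\rho}^{\rho}\Phi_{iy}Sa\,dy .
\]
Then $a_0$ is a connection and $\ze$ is a section of $E$. For $j<J$, the forms $S^ja_0$ and $S^j\ze$ lie within $\theta$ of $S^j\al$ and $S^j\eta$ in $H^N$.

\paragraph{Conjugated operator.}
The addition formula for the cosine and the Leibniz rule give
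\begin{align*}
\cos(\rho S)B(a,\be)&=B(a_0,\cos(\rho S)\be)-\rho B(\ze,\sin(\rho S)\be),\\
(L-S)B(a,\be)&=B(a,(L-S)\be)-B(Sa,\be).
\end{align*}
Therefore
\begin{equation}\label{conj}
D_a\sec(\rho S)R^s\,b=\sec(\rho S)R^s\,\D b,
\end{equation}
where
\[
\D b=db+\sum_{j=0}^s(-1)^j\binom sj
\Big(B(S^ja_0,R^jb)-\rho B(S^j\ze,TR^jb)\Big).
\]
The identity \eqref{conj} is immediate when $b$ is a Gaussian average $\int\chi(t)\Phi_tb_0\,dt$ of a smooth section. Both sides are continuous from $L^2$ to $H^{-2}$, so it holds for all $b\in L^2$.

Using $SR=LR-1$ and \eqref{transpose}, we find that the transpose of $\D$ is
\begin{equation}\label{A}
\begin{aligned}
\A u={}&du-(Zu)a_0+(s-2)u\,Sa_0-\rho ST(u\ze)\\
&+\sum_{l=1}^s\bar R^l(uf_l)+\rho\,\mathcal Bu .
\end{aligned}
\end{equation}
Here the $f_l$ are fixed linear combinations of the $S^ja_0$ with $1\le j\le s+1$, and $\mathcal Bu$ is a fixed linear combination of terms $T\bar R^l(uS^j\ze)$ with $l\ge0$ and $j\le s+1$. By Lemma \ref{comm}, $\mathcal B$ is uniformly bounded on $L^2$.

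Let $Y_i=e_i-a_0(e_i)Z$, and let $X_i=Y_i+\frac12\operatorname{div}Y_i$ be the associated skew-symmetric operators. Let $P$ be the self-adjoint operator $-i(Z+\frac12\operatorname{div}Z)$, and put
\[
\Ga=\rho P\tanh(\rho P)\ge0 .
\]
The operator $\Ga$ preserves real functions.

\begin{lemma}\label{high}
For a sufficiently large $s$, all sufficiently small $\rho,\theta$, and all smooth real functions $u$,
\[
\|u\|+\sum_i\|X_iu\|\le C\Big(\|\A u\|+\sum_l\|\bar R(uf_l)\|\Big).
\]
\end{lemma}

\begin{proof}
Put $k=s-2$, $G=\Ga+k$ and $\ze_i=\ze(e_i)$. By \eqref{positive}, the function
\[
q=-\sum_iY_i\ze_i+\nu\sum_i\ze_i^2
\]
satisfies $q\ge c_0>0$ for small $\theta$. It is uniformly bounded in $C^2$. Write $\mathbf x^2=\sum\|X_iu\|^2$ and $\mathbf y^2=\sum\|G\ze_iu\|^2$. Until \eqref{witten} the constants are independent of $k$.

Since $X_i$ is skew-symmetric and $G$ is symmetric,
\[
2(X_iu,G\ze_iu)=-(Gu,(Y_i\ze_i)u)+(u,[\Ga,X_i]\ze_iu)+([\Ga,\ze_i]u,X_iu).
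\]
We have $\|\Ga v\|\le\|Gv\|$. By Lemma \ref{comm}, the last two terms are therefore at most $C(\mathbf x+\mathbf y+\|u\|)\|u\|$ in absolute value. The first terms add up to $(Gu,qu)-\nu\sum(Gu,\ze_i^2u)$. Commuting $G$ with $\sqrt q$ and with $\ze_i$, we get
\begin{align*}
(Gu,qu)&\ge(G\sqrt q\,u,\sqrt q\,u)-C\|u\|^2\ge(kc_0-C)\|u\|^2,\\
|(Gu,\ze_i^2u)|&\le|(G\ze_iu,\ze_iu)|+C\|u\|^2\le C(\mathbf y+\|u\|)\|u\| .
\end{align*}
It follows that
\begin{equation}\label{witten}
\sum_i\|X_iu+G\ze_iu\|^2\ge\tfrac12\mathbf x^2+(kc_0-C)\|u\|^2 .
\end{equation}

Now evaluate \eqref{A} on $e_i$. By Lemma \ref{comm}(3), and since $Sa_0-\ze=O(\theta)$,
\[
(\A u)(e_i)=X_iu+G\ze_iu-\tfrac12(\operatorname{div}Y_i)u
+\sum_l\big(\bar R^l(uf_l)\big)(e_i)+r_i ,
\]
with $\|r_i\|\le C_{s,L}(\rho+\theta)\|u\|$. The divergences are bounded independently of $k$. We first take $k$ large and then $\rho,\theta$ small, so that the divergence terms and the $r_i$ are absorbed by \eqref{witten}.
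\end{proof}

\begin{lemma}\label{apriori}
There are $\rho_0,\theta,C>0$ such that $\|u\|\le C\|\A u\|$ for all smooth $u$, whenever $\rho\le\rho_0$ and $a$ is $(\rho,\theta)$--close to $\al$.
\end{lemma}

\begin{proof}
Otherwise there are $\rho_m,\theta_m\to0$, corresponding operators $\D_m$ and $\A_m$, and functions $u_m$ with $\|u_m\|=1$ and $\|\A_mu_m\|\to0$. We may assume that $u_m$ converges weakly to some $u\in L^2$.

Let $\be$ be a smooth section of $E$, and put $b=(L-S)^s\be$. Since $T$ is uniformly bounded and commutes with $S$, the terms of $\D_mb$ containing $\ze$ tend to zero. Hence $\D_mb\to(L-S)^sD_\al\be$ in $L^2$. Passing to the limit in $\langle\D_mb,u_m\rangle=\langle b,\A_mu_m\rangle$ gives $A_\al(L+S)^su=0$. There is no non-zero invariant quadratic differential, so $(L+S)^su=0$ and $u=0$.

By Lemma \ref{high} the norms $\|X_iu_m\|$ are bounded. Lemma \ref{comm}(4) shows that the sections $\bar R(u_mf_l)$ are bounded in $H^1$; here $X_i$ and $f_l$ also depend on $m$. These sections tend weakly to zero, hence strongly in $L^2$ by Rellich's theorem. Now Lemma \ref{high} gives $\|u_m\|\to0$, a contradiction.
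\end{proof}

\paragraph{Solution with loss of width.}
We fix $\rho_0$ and $\theta$ as in Lemma \ref{apriori}.

\begin{proposition}\label{solve}
There are $C$ and an integer $p>0$ with the following property. Let $0<\de<\rho\le\rho_0$, let $a$ be $(\rho,\theta)$--close to $\al$, and let $w$ be a $(\rho+\de)$--analytic section of $\Lambda^2E$. Then there is a section $\be$ of $E$ with
\[
D_a\be=w,\qquad |S^j\be|_{\rho-\de}\le C\de^{-p}|w|_{\rho+\de}\quad(0\le j\le J).
\]
\end{proposition}

\begin{proof}
Put $g=(L-S)^s\cos(\rho S)w$, so that $\|g\|_{H^N}\le C\de^{-s}|w|_{\rho+\de}$. Let $*$ be the bundle automorphism of $E$ with $\langle *e',e\rangle=(e',e)$. By Lemma \ref{apriori}, we can apply the Riesz theorem in the completion of $C^\infty(M)$ for the norm $\|\A v\|$. It gives $u\in L^2$ with $\|u\|+\|\A u\|\le C\|g\|$ and $(\A u,\A v)=\langle g,v\rangle$ for all smooth $v$. Thus $b=*\A u$ solves $\D b=g$. By \eqref{con j}, $\be=\sec(\rho S)R^sb$ solves $D_a\be=w$. It remains to estimate the derivatives of $\be$.

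Let $\mathcal H^m_j=\sum_{i\le j}S^iH^m$, with the quotient norm. Commuting with $S$, we see that a pseudodifferential operator of order $r$ maps $\mathcal H^m_j$ to $\mathcal H^{m-r}_j$. In the same way, multiplication by $f$ preserves $\mathcal H_j^m$ for $-1\le m\le N$, provided $f,Sf,\dots,S^jf\in H^N$. The operators $R$ and $\bar R$ preserve these spaces. By \eqref{T1}, $T$ maps $\mathcal H_j^m$ to $\mathcal H_{j+1}^m$ with uniformly bounded norm.

Let $d_E=d-\al\wedge S$. The formulas for $\D$ and $\A$ show that $\D-d_E$ and $\A-d_E$ map $\mathcal H^m_j$ to $\mathcal H^m_{j+2}$ for $-1\le m\le N$ and $j\le4N+4$. The choice of $J$ makes these bounds uniform. Identify $\Lambda^2E$ with the trivial line bundle by means of $\al$ and $\mu$. The operator $d_E*d_E-Z^2$ is then elliptic, with smooth coefficients and principal symbol $\sum\xi(e_i)^2+\xi(Z)^2$. We have
\[
(d_E*d_E-Z^2)u=g-Z^2u-(\D-d_E)*\A u-d_E*(\A-d_E)u .
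\]
If $u\in\mathcal H^m_{4m}$ with $0\le m\le N$, the right hand side lies in $\mathcal H^{m-1}_{4m+4}$. A parametrix then gives $u\in\mathcal H^{m+1}_{4m+4}$. By induction $u\in\mathcal H^{N+1}_{4N+4}$, and therefore
\[
b=\sum_{i\le4N+6}S^ib_i,\qquad \|b_i\|_{H^N}\le C\|g\|_{H^N}.
\]
The estimate for $\be$ follows from \eqref{sec}.
\end{proof}

\section{Analytic foliations via Newton's method}\label{s5}

\begin{theorem}\label{main}
Let $\F$ be a smooth cooriented codimension one foliation of a closed oriented real analytic 3--manifold $M$. If $\F$ is expanding and has no non-zero invariant quadratic differential, then it is a $C^\infty$ limit of real analytic foliations of $M$.
\end{theorem}

\begin{proof}
Choose $\al$ as in Proposition \ref{sub}, fix $N\ge5$, and keep the constants of Sect.~\ref{s4}. Put $r=2p+1$. Let $\chi$ be the product of a real polynomial and $e^{-t^2}$, chosen so that $\int\chi=1$ and $\int t^j\chi=0$ for $0<j<r$. For small $\ep>0$ define the connection
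\[
\al_0=\int_\RR\ep^{-1}\chi(t/\ep)\,\Phi_t\al\,dt .
\]
Its complex translate $\Phi_{iy}\al_0$ is obtained by replacing $\chi(t/\ep)$ with $\chi((t-iy)/\ep)$. By Taylor's formula, for $|y|\le\ep$,
\[
\Phi_{iy}\al_0=\sum_{j<r}\frac{(iy)^j}{j!}S^j\al+O(\ep^r)
\]
in each fixed Sobolev norm. Hence $\al_0$ is $(\ep,\theta/2)$--close to $\al$ for small $\ep$. Since $K(\Phi_t\al)=0$ for real $t$, the polynomial $K(\sum_{j<r}t^jS^j\al/j!)$ is divisible by $t^r$. Therefore $|K(\al_0)|_\ep=O(\ep^r)$.

Put $\sigma_m=\ep(2^{-1}+2^{-m-1})$ and $\de_m=\ep2^{-m-3}$, so that $\sigma_{m+1}=\sigma_m-2\de_m$. Suppose that $\al_m$ is $(\sigma_m,\theta)$--close to $\al$, and write $\mathsf e_m=|K(\al_m)|_{\sigma_m}$. Proposition \ref{solve}, with $\rho=\sigma_m-\de_m$, gives $\be_m$ with $D_{\al_m}\be_m=-K(\al_m)$. Put $\al_{m+1}=\al_m+\be_m$. By \eqref{quad} we have $K(\al_{m+1})=-\be_m\wedge S\be_m$, and so
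\[
|S^j\be_m|_{\sigma_{m+1}}\le C\de_m^{-p}\mathsf e_m\quad(j\le J),\qquad
\mathsf e_{m+1}\le C_1\de_m^{-2p}\mathsf e_m^2 .
\]
The numbers $\tau_m=C_1\de_{m+1}^{-2p}\mathsf e_m$ satisfy $\tau_{m+1}\le\tau_m^2$ and $\tau_0=O(\ep)$. Thus the sum of the numbers $\de_m^{-p}\mathsf e_m$ is $O(\ep^{p+1})$. For small $\ep$ the closeness condition is preserved at every step, and the iteration can be continued indefinitely.

The limit $\al_\infty$ is a real $\ep/2$--analytic connection with $K(\al_\infty)=0$ and $\|\al_\infty-\al\|_{H^N}=O(\ep)$. In particular it is of class $C^{N-2}$. In a flow box with $Z=\partial_t$ it reads
\[
\al_\infty=dt-g_1(x,t)\,dx_1-g_2(x,t)\,dx_2 ,
\]
where $g_1,g_2$ extend to jointly continuous functions which are holomorphic in $t$. Solutions of such differential equations depend analytically on their initial values. Hence the holonomy between segments of orbits of $Z$ is analytic in the flow parameter. By Lemma \ref{upgrade}, $\ker\al_\infty$ is a $C^{N-3}$ limit of analytic foliations of $M$. Since $\ep$ is arbitrarily small and $N$ arbitrarily large, the theorem follows.
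\end{proof}

\paragraph{Minimal foliations.}
A foliation is minimal if all its leaves are dense. We say that its holonomy is {\it not locally discrete} if there are transverse intervals $I'\Subset I$ and holonomy maps $g_m$ defined on $I$, none equal to the identity on $I'$, which converge to the identity in the $C^\infty$ topology. The next proof uses the renormalization method for producing flows in the closure of a pseudogroup \cite{Na}\cite{Re}.

\begin{theorem}\label{minimal}
Let $\F$ be a smooth cooriented codimension one foliation of a closed oriented real analytic 3--manifold. If $\F$ is minimal and expanding, and its holonomy is not locally discrete, then it is a $C^\infty$ limit of real analytic foliations.
\end{theorem}

\begin{proof}
By Theorem \ref{main}, it suffices to show that every invariant quadratic differential $U$ vanishes. Identify a finite union of transverse intervals, including $I$, with an open subset of $\RR$. We choose it so that it contains a compact set $Q\supset I'$ whose interior meets every leaf.

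Expansion and compactness give $r>0$ and finitely many holonomy maps with the following property. Each $x\in Q$ is sent by one of them to a point $y\in Q$, and the inverse map is defined on $[y-r,y+r]$ with derivative in $[c,1/2]$, for a fixed $c>0$. Composing $k$ such inverses, we get holonomy maps $c_k$ on intervals $[y_k-r,y_k+r]$, with $y_k\in Q$ and $c_k(y_k)=x$. The numbers $\lambda_k=c_k'(y_k)$ satisfy $c\le\lambda_{k+1}/\lambda_k\le1/2$. Put
\[
\psi_k(z)=\lambda_k^{-1}\big(c_k(y_k+z)-x\big).
\]
By the chain rule, each derivative of $\log\psi_k'$ is bounded by a geometric series. So the maps $\psi_k$, for all $x$ and $k$, form a precompact family of smooth embeddings of $[-r,r]$, with derivatives bounded below.

Choose $x_m\in I'$ with $d_m=g_m(x_m)-x_m\ne0$. Given a small $t>0$, apply the construction to $x=x_m$ and choose $k$ with $ct\le|d_m|/\lambda_k\le t$. As $m\to\infty$,
\[
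\lambda_k^{-1}\big(g_m(x_m+\lambda_kz)-x_m\big)=z+d_m/\lambda_k+o(1)
\]
in $C^\infty$ on bounded intervals. Hence a subsequence of the holonomy maps $c_k^{-1}g_mc_k$ converges to a map which, in a limit chart $\psi_t$, is a translation of length between $ct$ and $t$. This map preserves $U$. Let $t\to0$ along a sequence for which the charts $\psi_t$ and their centres converge. Difference quotients show that, in the limit coordinate $z$, the differential $U$ has zero Lie derivative along $\partial_z$. Thus $U$ is a constant multiple of $dz^2$ on an open interval.

By minimality, either $U=0$, or $U$ is smooth and nowhere zero. In the second case $|U|^{1/2}$ is a continuous invariant transverse metric on the compact manifold. This is incompatible with expansion.
\end{proof}

\section{Examples}\label{s6}

Let $\Sigma$ be a closed oriented surface. The suspension of a representation $\varrho:\pi_1(\Sigma)\to\Diff^\infty_+(S^1)$ is a foliation transverse to the fibres of a circle bundle. We may take this bundle to be analytic, with the standard analytic structure on the fibre over the base point. A nearby analytic foliation is still transverse to the fibres, and its holonomy is an analytic representation close to $\varrho$. Theorem \ref{minimal} therefore has the following consequence.

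\begin{corollary}\label{actions}
Every minimal expanding action of $\pi_1(\Sigma)$ by orientation preserving smooth circle diffeomorphisms which is not locally discrete is a $C^\infty$ limit of real analytic actions of $\pi_1(\Sigma)$.
\end{corollary}

\begin{example}
Suppose that the image of $\varrho$ contains an irrational rotation and an element $g$ which is not a rotation. The action is minimal and not locally discrete. The derivative of $g$ exceeds some $\lambda>1$ on an interval, and powers of the rotation bring every point into that interval. So the action is expanding, and Corollary \ref{actions} applies. No Diophantine condition is needed, and the rotation may correspond to any element of $\pi_1(\Sigma)$.

Such an action need not be conjugate to an analytic one. In genus three, send one standard generator of each handle to the identity. Send the other three to an irrational rotation, a hyperbolic M\"obius map, and a non-trivial diffeomorphism which is the identity on an interval.
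\end{example}

\begin{example}
Let $\F$ be minimal, and let $f$ be a holonomy map with a fixed point $x_0$ at which $f'(x_0)=\lambda<1$. Suppose that holonomy maps $g_m$ converge smoothly to the identity near $x_0$, with $g_m(x_0)\ne x_0$. Choose a smooth coordinate in which $f(z)=\lambda z$. Suitable conjugates $f^{-k}g_mf^k$ converge to arbitrarily short non-trivial translations, so all short translations are limits of holonomy maps.

Every point near $x_0$ can thus be moved arbitrarily close to $x_0$ with derivative at least $1/2$, and then expanded by a high power of $f^{-1}$. By minimality $\F$ is expanding, and Theorem \ref{minimal} applies. Apart from minimality, this criterion involves only one transverse interval.
\end{example}

\section{Appendix}

\subsection{Functions of the transverse derivative}

Let $\lambda(\tau)=1/(2\sinh(\pi\tau/2))$ and $\kappa=-\lambda'$. We use the Fourier integrals
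\begin{gather*}
\frac1{\cosh x}=\int_\RR\frac{e^{ix\tau}\,d\tau}{2\cosh(\pi\tau/2)},\qquad
\tanh x=\int_\RR\sin(x\tau)\lambda(\tau)\,d\tau,\\
\gamma(x):=x\tanh x=\int_\RR(1-\cos x\tau)\,\kappa(\tau)\,d\tau .
\end{gather*}
For small $\rho$ they lead to the operators
\begin{gather*}
\sec(\rho S)=\int_\RR\frac{\Phi_{\rho\tau}\,d\tau}{2\cosh(\pi\tau/2)},\qquad
T=\pv\int_\RR\Phi_{\rho\tau}\,\lambda(\tau)\,d\tau,\\
-\rho ST=\pv\int_\RR(1-\Phi_{\rho\tau})\,\kappa(\tau)\,d\tau .
\end{gather*}
On Gaussian averages, the Fourier transform gives $\cos(\rho S)\sec(\rho S)=1$ and $\sin(\rho S)\sec(\rho S)=T$. The Poisson formula for a strip gives $\sec(\rho S)\cos(\rho S)f=f$ for every $\rho$--analytic $f$. We also have
\begin{equation}\label{T1}
T=ST_1,\qquad T_1=\int_0^\infty\lambda(\tau)\int_{-\rho\tau}^{\rho\tau}\Phi_t\,dt\,d\tau ,
\end{equation}
and $T_1$ is uniformly bounded on the Sobolev spaces in use. As a function of $t=\rho\tau$, the kernel of $\sec(\rho S)$ is holomorphic for $|\operatorname{Im}t|<\rho$, with simple poles at $\pm i\rho$. Translating and differentiating it, we obtain
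\begin{equation}\label{sec}
|S^j\sec(\rho S)f|_{\rho-\de}\le C_j\,\de^{-j-1}\|f\|_{H^N}.
\end{equation}

\begin{lemma}\label{comm}
With the notation of Sect.~\ref{s4}, the following estimates hold uniformly for small $\rho$ and $\theta$. The constants in (1)--(3) are independent of $s$ and $L$.
\begin{enumerate}
\item $\|[\Ga,f]v\|\le C\rho\|f\|_{C^2}\|v\|$ for functions $f$ and $v$.
\item $\|[\Ga,X_i]v\|\le C\big(\rho\sum_j\|X_jv\|+\|\Ga v\|+\|v\|\big)$.
\item For sections $e$ of $E$, we have $\|Te\|\le C\|e\|$ and
\[
\|(-\rho STe)(e_i)-\Ga(e(e_i))\|\le C\rho\|e\|.
\]
\item $\|\bar R(vf)\|_{H^1}\le C\|f\|_{C^1}\big(\|v\|+\sum_j\|X_jv\|\big)$ for sections $f$ of $E$.
\end{enumerate}
\end{lemma}

\begin{proof}
The unitary group $U_t=e^{itP}$ is given by $U_tv=(\Phi_t\mu/\mu)^{1/2}\Phi_tv$, and
\[
\Ga=\pv\int(1-U_{\rho\tau})\kappa(\tau)\,d\tau .
\]
Call a family of functions $m_t$ {\it controlled} if $m_0=0$ and its first two $t$--derivatives are bounded by $Ce^{c|t|}$. For such a family,
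\begin{equation}\label{basic}
\Big\|\pv\int m_{\rho\tau}U_{\rho\tau}\,\kappa(\tau)\,d\tau\Big\|\le C\rho .
\end{equation}
Indeed, write $m_t=t\dot m_0+O(t^2e^{c|t|})$. The linear term contributes $i\rho\,\dot m_0\,\gamma'(\rho P)$, and $\gamma'$ is bounded. The remainder contributes $O(\rho^2)$. The same bound holds with the two factors in the other order, or with $\lambda$ in place of $\kappa$.

For (1), use $[U_t,f]=(\Phi_tf-f)U_t$ in \eqref{basic}.

For (2), the fields $Y_j$ and $Z$ span $TM$, so we can write
\begin{equation}\label{frame}
U_{-t}X_iU_t-X_i=\sum_jm^j_tX_j+m'_tP+m''_t
\end{equation}
with controlled coefficients. Multiply on the left by $U_t$ and integrate against $\kappa$. By \eqref{basic},
\[
\|[\Ga,X_i]v\|\le C\rho\Big(\sum_j\|X_jv\|+\|Pv\|+\|v\|\Big).
\]
Now use the inequality $|x|\le\gamma(x)+1$.

For (3), express $\Phi_{-t}e_i$ in terms of the $e_j$ and $Z$. This gives
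\[
(\Phi_te)(e_i)=U_t(e(e_i))+\sum_jm^{ij}_t\,U_t(e(e_j))
\]
with controlled $m^{ij}_t$. Both claims follow from \eqref{basic} and $\|\tanh(\rho P)\|\le1$.

For (4), the last formula shows that the components of $\bar R(vf)$ are sums of terms $\int_0^\infty e^{-Lt}U_{-t}(g_t\,vf(e_j))\,dt$. Here the smooth functions $g_t$ and their derivatives grow at most exponentially. Apply a smooth vector field and move it past $U_{-t}$, as in \eqref{frame}. The resulting terms containing $X_j$, or no derivative, have the required bound. In the terms containing $P$, use $iU_{-t}P=-\partial_tU_{-t}$ and integrate by parts in $t$.
\end{proof}

\subsection{Transversely analytic foliations}

We use the theorem of Grauert and Morrey, combined with Whitney approximation: for finite $r\ge1$, analytic maps between paracompact real analytic manifolds are dense among $C^r$ maps in the strong $C^r$ topology \cite{Gr}\cite[Ch.~2]{Hi}. The argument below follows the usual proof that $C^r$ manifolds can be smoothed \cite[Ch.~2]{Hi}.

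\begin{lemma}\label{upgrade}
Let a foliation of $M$ be defined by $C^r$ submersions $f_j:O_j\to\RR$, with $r\ge2$, whose transition maps are analytic. Then its tangent plane field is a $C^{r-1}$ limit of tangent plane fields of analytic foliations of $M$.
\end{lemma}

\begin{proof}
We may assume that the cover is finite and that each $f_j$ is the last component of a $C^r$ chart $(x_j,f_j):O_j\to\RR^2\times\RR$. Suppose that $W=O_1\cup\dots\cup O_{j-1}$ has a $C^r$--compatible analytic structure in which $f_1,\dots,f_{j-1}$ are analytic. Then $f_j$ is analytic on $W\cap O_j$. On this open set replace $x_j$ by an analytic map $\tilde x_j$ which is close to it in the strong $C^r$ topology.

If the approximation is fine enough, $\tilde x_j$ extends by $x_j$ to a $C^r$ map on $O_j$, and $(\tilde x_j,f_j)$ is still a chart. This chart extends the analytic structure to $W\cup O_j$. By induction we obtain an analytic manifold $M'$ on which the foliation is analytic, and for which the identity $M\to M'$ is a $C^r$ diffeomorphism. Approximate the identity in $C^r$ by analytic diffeomorphisms $M\to M'$, and pull the foliation back by them.
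\end{proof}

\end{document}
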